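\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\Gm{\mathbb{G}_m}
\def\O{\mathcal{O}}
\def\ca{\mathcal{A}}
\def\cc{\mathcal{C}}
\def\cm{\mathcal{M}}
\def\cz{\mathcal{Z}}
\def\<{\langle}
\def\>{\rangle}
\def\ol#1{\overline{#1}}
\def\Zhat{\widehat{Z}}

\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sn}{sn}

\begin{document}

\title{The Logarithmic Chow Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

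\begin{abstract}
A cycle in a simple normal crossings pair can be kept transverse to the boundary as it degenerates if the ambient variety is allowed to expand. Logarithmic Hilbert and Quot spaces are built on this principle, but the corresponding Chow variety has been constructed only in special cases. We construct it for cycles of any dimension on any projective pair in characteristic zero, and prove that it has a projective coarse space. The main step is to attach a Chow form to every transverse cycle on an expansion, smoothable or not. As an application, we obtain cycle maps for logarithmically flat sheaves and for logarithmic stable maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. Let $X$ be a smooth projective variety over $k$ with an ample line bundle $H$, and let $D=D_1+\dots+D_r$ be a simple normal crossings divisor. Write $L_i=\O(D_i)$, and let $s_i$ be the section of $L_i$ that cuts out $D_i$. Let $T=\Gm^r$, with character lattice $M$ and cocharacter lattice $N=\Z^r$. We use the relative cycles of Suslin and Voevodsky \cite{SV} and the logarithmic structures of Kato \cite{Kato}. The letter $\kappa$ always denotes an algebraically closed extension of $k$.

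Let $\pr:E\to X$ be the $T$-torsor of tuples $(e_1,\dots,e_r)$ of non-zero vectors $e_i\in L_i$, on which $\lambda\in T$ acts by $e_i\mapsto\lambda_i^{-1}e_i$. The morphism
\[\tau=(s_1/e_1,\dots,s_r/e_r):E\to\A^r\]
is smooth and $T$-equivariant. Its fiber over $(1,\dots,1)$ is $X\setminus D$. Its special fibers are the torus bundles over strata of $D$ that occur as interiors of components of expanded degenerations. For $w\in\Q^r_{\geq0}$, let $E_w$ be the fiber of $\tau$ over $\lim_{z\to0}z^w$. For all other $w\in N_\Q$, let $E_w$ be empty. Given a cycle $W$ on a $T$-scheme and $u\in N_\Q$, its \emph{initial degeneration} is the limit cycle $\ini_uW=\lim_{z\to0}z^{nu}\cdot W$, for any $n>0$ with $nu\in N$.

\begin{definition}\label{d:system}
An \emph{initial system} on a $T$-scheme over $\kappa$ is a collection $(Z_w)_{w\in N_\Q}$ of effective $d$-cycles such that
\begin{enumerate}
\item[(I1)] there is a finite rational polyhedral subdivision of $N_\R$ for which $Z_w$ depends only on the open cell containing $w$;
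\item[(I2)] for $w,u\in N_\Q$, we have $Z_{w+\epsilon u}=\ini_uZ_w$ for all small rational $\epsilon>0$.
\end{enumerate}
A \emph{logarithmic $d$-cycle} on $(X,D)$ over $\kappa$ is an initial system on $E_\kappa$ with $Z_w$ supported in $E_w$ for all $w$. Its \emph{degree} is the $H$-degree of the finite sum $\sum_w\pr_*Z_w$.
\end{definition}

This describes a transverse cycle on an expansion without choosing the expansion. A cell of dimension $j$ corresponds to a stratum of codimension $j$. For $w$ in that cell, $Z_w$ is invariant under a $j$-dimensional torus and descends to a $(d-j)$-cycle on the stratum. Condition (I2) says that the cycles on adjacent components match along the stratum, with multiplicities.

For a fan $\Sigma$, let $\ca_\Sigma$ be the quotient stack of its toric variety by the dense torus. A \emph{charted stack} is a Deligne--Mumford stack $S$ of finite type over $k$ together with a morphism $S\to\ca_\Sigma$, from which it inherits a logarithmic structure. Every fine saturated logarithmic scheme of finite type is \'etale locally of this form. A subdivision of $\Sigma\times\R^r_{\geq0}$ gives a $T$-equivariant modification $S'\to S\times\A^r$. The quotient of $E\times_{\A^r}S'$ by $T$ is the associated \emph{expansion} of $X\times S$.

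\begin{definition}\label{d:family}
A \emph{family of logarithmic $d$-cycles} over $S$ consists of such a modification $S'$ and a $T$-invariant effective relative $d$-cycle $Z$ on $E\times_{\A^r}S'\to S'$.
\end{definition}

A \emph{logarithmic point} of $S$ over $\kappa$ is a logarithmic morphism to $S$ from $(\Spec\kappa,\kappa^*\times\Q_{\geq0})$. A family $Z$ has a value $Z_\xi$ at each logarithmic point $\xi$, and this value is a logarithmic cycle (Lemma \ref{l:value}). We identify families with the same values, so refining the subdivision does not change a family.

\begin{theorem}\label{t:main}
For all $d,\delta\geq0$, there is a charted stack $\Chow^{\log}_{d,\delta}(X,D)$, proper over $k$ and with projective coarse space, that carries a family $\cz$ with the following property. For every $\kappa$, the assignment $\xi\mapsto\cz_\xi$ is an equivalence from the groupoid of its logarithmic points over $\kappa$ to the set of logarithmic $d$-cycles of degree $\delta$ over $\kappa$.
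\end{theorem}

The classical Chow variety represents its functor only on seminormal schemes \cite[I.3.21]{Kollar}, and the logarithmic Quot space is algebraic only after a choice of subdivision \cite{KHQuot}. Our universal property carries both qualifications. An \emph{alteration} $S_1\to S$ will mean the pullback of $\ca_{\Sigma_1}\to\ca_\Sigma$, where $\Sigma_1$ is obtained from $\Sigma$ by subdividing and passing to a sublattice of finite index. It is proper and does not change the logarithmic points. We write $S_1^{\sn}$ for the seminormalization of $S_1$.

\begin{theorem}\label{t:universal}
Let $Z$ be a family of logarithmic $d$-cycles over a charted stack $S$. There is an alteration $S_1\to S$ and a logarithmic morphism
\[g:S_1^{\sn}\to\coprod_\delta\Chow^{\log}_{d,\delta}(X,D)\]
with $Z_\xi=\cz_{g(\xi)}$ for all logarithmic points $\xi$. On $S_1^{\sn}$, such a morphism is unique up to unique isomorphism.
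\end{theorem}

Our application is to cycle maps. Without a boundary, the Gromov--Witten/Donaldson--Thomas correspondence can be formulated on the Chow variety, which receives maps from both moduli spaces \cite[Sec.~4.1]{Okounkov}. The next result supplies a common target in the logarithmic setting.

\begin{theorem}\label{t:cyclemaps}
Let $S$ be a charted stack. Each of the following determines a family of logarithmic $d$-cycles over $S$, and hence a morphism as in Theorem \ref{t:universal}:
\begin{enumerate}
\item a coherent sheaf on an expansion of $X\times S$ whose pullback to $E\times_{\A^r}S'$ is flat over $S'$ with fibers of dimension at most $d$;
\item a logarithmic morphism $Y\to X$, where $Y\to S$ is a proper, logarithmically smooth family of fine saturated logarithmic schemes of relative dimension $d$.
\end{enumerate}
\end{theorem}

The flatness in (1) is the algebraic transversality imposed in the logarithmic Quot space \cite[Sec.~1]{KHR}. In (2), relative dimension means the rank of the logarithmic differentials. The case $d=1$ includes logarithmic stable maps \cite{GS}.

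Moduli of subschemes and quotient sheaves on expansions were constructed by Li and Wu \cite{LW} for smooth $D$, by Maulik and Ranganathan \cite{MRDT} in dimension at most one, and by Kennedy-Hunt \cite{KHQuot} in general. Kennedy-Hunt and Ranganathan \cite{KHR} proved that these spaces are bounded. They remark that the secondary polytope part of their argument concerns an ``as-yet-undefined logarithmic Chow variety.'' The earlier constructions for cycles that we know of treat zero-cycles \cite{MRcurves} and divisors, in particular curves on surfaces \cite{KHPT,MRtoric}. Theorems \ref{t:main} and \ref{t:universal} place no restriction on dimension or codimension.

The difficulty is that a logarithmic cycle need not be a limit of ordinary cycles, so it has no evident Chow form. We compactify $E$ and complete each $Z_w$ by adding projections of the cycles $Z_{w'}$ for $w'\neq w$. This is a version for algebraic cycles of the orthant shooting of Dickenstein, Feichtner and Sturmfels \cite[Thm 2.2]{DFS}, which Fink \cite{Fink} extended to arbitrary tropical cycles. Their constructions recover the weights and valuations of the extreme terms of a Chow form, whereas we need the coefficients. The Chow forms of the completed cycles glue to a point of a toric stack, and the logarithmic Chow variety is closed in a finite union of such stacks.

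We do not determine which logarithmic cycles can be smoothed, and we do not construct a non-reduced structure on the moduli space.

Sections 2 and 3 collect what we need about cycles and logarithmic geometry. Section 4 treats initial systems of points in a projective space. Section 5 constructs the Chow form of a logarithmic cycle. Theorems \ref{t:main}, \ref{t:universal} and \ref{t:cyclemaps} are proved in sections 6, 7 and 8.

\section{Cycles and Initial Systems}

\subsection{Relative cycles}
Our references are \cite[Sec.~3--4]{SV}, \cite[I.3]{Kollar} and \cite{Fulton}. An effective relative $d$-cycle $Z$ on a morphism $Y\to S$ of finite type has a fiber $Z_y$ at every geometric point $y$ of $S$. The fibers are effective $d$-cycles, they determine $Z$, and they are compatible with specialization along discrete valuation rings. Relative cycles depend only on the reduction of $S$ and satisfy \'etale descent. They can be pulled back along any change of base, restricted to open subsets of $Y$, and pushed forward along proper maps. A coherent sheaf that is flat over $S$, with fibers of dimension at most $d$, defines a relative $d$-cycle. Specialization commutes with proper pushforward and flat pullback.

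For a projective scheme $P\subset\P^n$, Chow forms embed the Chow variety $\Chow_{d,\delta}(P)$ in the space $\P(V)$ of lines in a representation $V$ of $\mathrm{GL}_{n+1}$ \cite[Ch.~4]{GKZ}. Chow forms commute with specialization, and $\Chow_{d,\delta}(P)$ carries a universal relative cycle.

\begin{lemma}\label{l:closed}
Let $Z,Z'$ be effective relative cycles on $Y\to S$, and let $F\subset Y$ be closed. The locus where $Z_y$ is supported in $F$ and the locus where $Z_y=Z'_y$ are closed in $S$.
\end{lemma}

\begin{proof}
By generic flatness, $S$ has a finite stratification over which both cycles are sums of flat subschemes. Hence the two loci are constructible. They are stable under specialization because the fibers of a relative cycle are compatible with it.
\end{proof}

We also push cycles forward along morphisms $f$ that are not proper. For a prime cycle $W$, we set $f_*W=\deg(W/\ol{f(W)})\,\ol{f(W)}$ if $f$ preserves the dimension of $W$, and $f_*W=0$ otherwise. This is compatible with composition. For an open immersion, it is the closure.

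\subsection{Initial systems}
All of our $T$-schemes are $T$-stable locally closed subschemes of a projective space with a linear action.

\begin{lemma}\label{l:constant}
For an effective cycle $W$ on a $T$-scheme $Y$, the cycles $\ini_uW$, $u\in N_\Q$, form an initial system.
\end{lemma}

\begin{proof}
Restriction to a $T$-stable open subset commutes with limits, so we may assume that $Y$ is projective. Decompose the Chow form of $W$ into weight vectors $v_\chi$. The Chow form of $\ini_uW$ is the sum of those non-zero $v_\chi$ for which $\<\chi,u\>$ is least. Both conditions follow, with the normal fan of the weight polytope as the subdivision.
\end{proof}

\begin{lemma}\label{l:finite}
Let $Z$ be an initial system on $Y$. Let $T'\subset T$ be a subtorus that acts freely on $Y$, with cocharacter lattice $N'$, and let $f$ be a $T'$-invariant morphism on $Y$. If $f_*Z_w\neq0$, then the open cell containing $w$ meets $w+N'_\R$ only in $w$. In particular, each translate of $N'_\Q$ contains only finitely many such $w$.
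\end{lemma}

\begin{proof}
Suppose the cell contains $w+\epsilon u$ for some non-zero $u\in N'$. Then $Z_w=\ini_uZ_w$, so $Z_w$ is invariant under the one-parameter subgroup $u$. Thus $f$ lowers the dimension of every component of $Z_w$.
\end{proof}

Taking $T'=T$ shows that only the vertices of the subdivision contribute to the degree in Definition \ref{d:system}.

\section{Logarithmic Geometry}

\subsection{Logarithmic points}
We refer to \cite[Sec.~5]{OlssonLog} and \cite{AW} for the stacks $\ca_\Sigma$. Write $N_\Sigma$, $T_\Sigma$ and $Y_\Sigma$ for the lattice, the torus and the toric variety of a fan $\Sigma$, and write elements of $\kappa^*\times\Q$ as $at^\gamma$. The logarithmic points of $Y_\Sigma$ are the expressions $at^x$, where $a\in T_\Sigma(\kappa)$ and $x$ is a rational point of $|\Sigma|$. The point underlying $t^x$ is $\lim_{z\to0}z^x$, the distinguished point of the cone whose relative interior contains $x$.

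It follows that the logarithmic points of $\ca_\Sigma$ are the rational points of $|\Sigma|$ and have no automorphisms. A logarithmic point $\xi$ of a charted stack $S$ consists of a $\kappa$-point $s$, a rational point $x\in|\Sigma|$, and an isomorphism in $\ca_\Sigma$ between the image of $s$ and $\lim z^x$. An alteration is an equivalence on logarithmic points. A logarithmic morphism to $S$ has at most one lift to an alteration. The lift exists exactly when each cone of the source, with its lattice, maps into a cone of the alteration.

Let $\Sigma'$ be a fan in $N_\Sigma\times N$ that maps to $\Sigma$, and set
\[S'=S\times_{\ca_\Sigma}[Y_{\Sigma'}/T_\Sigma].\]
The torus $T$ acts on $S'$ over $S$. When $\Sigma'$ subdivides $\Sigma\times\R^r_{\geq0}$, this is the modification in Definition \ref{d:family}. A logarithmic point $\xi$ identifies the fiber of $S'$ over $s$ with the fiber of $Y_{\Sigma'}$ over $\lim z^x$. For rational $w$ with $(x,w)\in|\Sigma'|$, we let
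\[y(\xi,w)=\lim_{z\to0}z^{(x,w)}\in S'(\kappa).\]
The \emph{value} of a family $Z$ at $\xi$ is defined by $(Z_\xi)_w=Z_{y(\xi,w)}$ for $w\in\Q^r_{\geq0}$, and by $(Z_\xi)_w=0$ for other $w$.

\begin{lemma}\label{l:value}
The value $Z_\xi$ is a logarithmic cycle.
\end{lemma}

\begin{proof}
The point $y(\xi,w)$ lies over $\lim z^w\in\A^r$ and depends only on the open cone containing $(x,w)$. This gives the support condition and (I1).

For (I2), we may take $u$ integral. If $w$ and $w+\epsilon u$ lie in the orthant, then $y(\xi,w+\epsilon u)=\lim z^u\cdot y(\xi,w)$. In this case (I2) follows from $T$-invariance and compatibility with specialization. If $w$ lies in the orthant and $w+\epsilon u$ does not, then some coordinate of $\tau$ is a negative power of $z$ on $z^u\cdot E_w$, so the limit is empty. If $w$ is outside the orthant, both sides vanish.
\end{proof}

\subsection{Closed conditions}
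Call a map of fans \emph{equidimensional} if it sends every cone onto a cone. As in \cite[Sec.~4]{AK}, any map of fans becomes equidimensional after subdividing the target and pulling the subdivision back to the source. Indeed, choose a finite rational hyperplane arrangement whose closed half-spaces cut out the images of all the cones. A cone lying in a closed chamber meets each image in a face, so any subdivision refining the arrangement will do.

\begin{lemma}\label{l:spread}
Suppose that $\Sigma'\to\Sigma$ is equidimensional, and let $F\subset S'$ be closed and $T$-stable. There is a reduced closed substack of $S$ whose logarithmic points are exactly those $\xi$ for which all the points $y(\xi,w)$ lie in $F$.
\end{lemma}

\begin{proof}
Let a cone $\rho'$ of $\Sigma'$ map onto $\rho$. The subtorus spanned by $\rho'$ surjects onto the subtorus spanned by $\rho$. Therefore $T$ acts transitively on each fiber of the map between the corresponding orbits. Also, each rational $x$ in the relative interior of $\rho$ lifts to a rational point in the relative interior of $\rho'$. Hence the fiber of $S'$ over the point underlying $\xi$ is the union of the $T$-orbits of the points $y(\xi,w)$.

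The dominant morphism $Y_{\Sigma'}\to Y_\Sigma$ thus has fibers of dimension $r$. Its target is normal, so it is universally open by Chevalley's criterion \cite[14.4.4]{EGA}. The image of $S'\setminus F$ in $S$ is then open, and its complement is the required substack.
\end{proof}

\section{Logarithmic Vectors}

In this section, we classify initial systems of points in a projective space and construct their moduli. The stack that we obtain is a variant of the secondary toric varieties of \cite{GKZ,KSZ} and of their logarithmic versions in \cite{OlssonAV,AM,KHPT}. We allow repeated weights, and we do not divide by $T$.

Let $V=\bigoplus_{\chi\in M}V_\chi$ be a finite-dimensional representation of $T$. After enlarging $V$, we may assume that $V_\chi\neq0$ for every lattice point $\chi$ in the convex hull of the weights. Let $\Delta$ be a lattice polytope in that convex hull, and let $A=\Delta\cap M$. A function $\psi:A\to\R$ is \emph{convex} if every point $(\chi,\psi(\chi))$ lies on the lower convex hull of its graph. We call $\chi$ a \emph{vertex} of $\psi$ if $(\chi,\psi(\chi))$ is a vertex of the hull.

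\begin{definition}
A \emph{logarithmic vector} over $\kappa$ with polytope $\Delta$ is a pair $R=(\psi,v)$. Here $\psi:A\to\Q$ is convex, and $v=(v_\chi)_{\chi\in A}$ has $v_\chi\in V_\chi\otimes\kappa$, with $v_\chi\neq0$ at each vertex of $\psi$. We consider $R$ up to adding a constant to $\psi$ and scaling $v$. Its \emph{initial form} $\ini_wR\in\P(V)(\kappa)$ is the sum of the $v_\chi$ for which $\psi(\chi)+\<\chi,w\>$ is least.
\end{definition}

One should think of $R$ as $\sum t^{\psi(\chi)}v_\chi$.

\begin{proposition}\label{p:glue}
The map $R\mapsto(\ini_wR)_w$ is a bijection from logarithmic vectors, with all possible polytopes, to initial systems of points of $\P(V)$.
\end{proposition}

\begin{proof}
The initial forms of $R$ clearly satisfy (I1) and (I2). Conversely, let $(b_w)$ be an initial system of points, and fix a subdivision as in (I1). Write $b_\sigma$ for the value on the interior of a cell $\sigma$, and $\Delta_\sigma$ for the weight polytope of $b_\sigma$. Suppose that $\sigma$ is a face of $\sigma'$, and that $w$ and $w'$ are rational points of their interiors. The segment $(w,w']$ lies in the interior of $\sigma'$, so
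\begin{equation}\label{e:star}
b_{\sigma'}=\ini_{w'-w}b_\sigma.
\end{equation}
Thus $\Delta_{\sigma'}$ is the face of $\Delta_\sigma$ on which $w'-w$ is least. The case $\sigma=\sigma'$ shows that $\Delta_\sigma$ is orthogonal to $\sigma$.

Let $\Lambda_\sigma$ be the set of pairs $(v_\sigma,a_\sigma)$, where $v_\sigma$ is a vector representing $b_\sigma$, and $a_\sigma$ is a rational affine function on $\Delta_\sigma$ such that $a_\sigma(\chi)+\<\chi,w\>$ is independent of $\chi$ for $w\in\sigma$. This is a torsor under $\kappa^*\times\Q$. Restriction to faces gives isomorphisms $\Lambda_\sigma\to\Lambda_{\sigma'}$ that are compatible with composition. The torsors therefore form a local system on $N_\R$. Since $N_\R$ is simply connected, there is a compatible choice of pairs, unique up to $\kappa^*\times\Q$.

For $w$ in the interior of $\sigma$, set $\phi(w)=a_\sigma(\chi)+\<\chi,w\>$ with $\chi\in\Delta_\sigma$. By \eqref{e:star}, on the open star of $\sigma$ we have
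\[\phi(w)=\min_{\chi\in\Delta_\sigma}\bigl(a_\sigma(\chi)+\<\chi,w\>\bigr).\]
So $\phi$ is locally concave, hence concave, and its superdifferential on the interior of $\sigma$ is $\Delta_\sigma$. By Legendre duality, $\Delta=\bigcup\Delta_\sigma$ is a lattice polytope, and $\psi(\chi)=\max_w(\phi(w)-\<\chi,w\>)$ is a convex function on $\Delta$. The faces of its graph are the graphs of the $a_\sigma$.

Let $\chi\in\Delta\cap M$. The cells with $\chi\in\Delta_\sigma$ make up the set where $\phi(w)-\<\chi,w\>$ is greatest. This set is convex, hence connected. The weight $\chi$ component of $v_\sigma$ is preserved under incidences between such cells, so it is a single vector $v_\chi$. It is non-zero if $\chi$ is a vertex of $\psi$. Then $R=(\psi,v)$ has initial forms $b_w$. Any logarithmic vector with these initial forms gives a compatible choice of pairs and is recovered from that choice, which proves uniqueness.
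\end{proof}

Fix $\Delta$. The convex functions on $A$ form a rational polyhedral cone $K$ in $\R^A/\R$. The set of vertices of $\psi$ is constant on the interior of each face of $K$, and it can only shrink on passing to a smaller face. Cut $K\times N_\R$ by all the hyperplanes
\[w_i=0,\qquad\psi(\chi)+\<\chi,w\>=\psi(\chi')+\<\chi',w\>.\]
Next cut $K$ by finitely many rational hyperplanes $\ell=0$, and pull these back to $K\times N_\R$. If we use enough of them, we obtain a fan $\Sigma$ with support $K$ and an equidimensional map of fans $\Sigma'\to\Sigma$ with $|\Sigma'|=K\times N_\R$.

Let $U\subset Y_\Sigma\times\prod_{\chi\in A}V_\chi$ be the open set defined as follows: over the orbit of a cone $\rho$, we require $v_\chi\neq0$ at the vertices of a function in the interior of $\rho$. The torus $G=\Gm^A$ acts on $Y_\Sigma$ through $G/\Gm=T_\Sigma$, and on $V_\chi$ by $g_\chi^{-1}$. Put $\cm_\Delta=[U/G]$, with its natural morphism to $\ca_\Sigma$.

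\begin{proposition}\label{p:stack}
The stack $\cm_\Delta$ is a proper Deligne--Mumford stack with projective coarse space. Its logarithmic points are the logarithmic vectors with polytope $\Delta$, and they have no automorphisms. If $\cm'_\Delta\to\cm_\Delta$ is associated to $\Sigma'$, there is a $T$-equivariant morphism $\beta:\cm'_\Delta\to\P(V)$ with $\beta(y(R,w))=\ini_wR$.
\end{proposition}

\begin{proof}
Choose a weight basis of $\prod_{\chi\in A}V_\chi$, with weights $\chi_j$ for $j\in J$. This makes $U$ a toric variety. The support of its fan consists of the $(\psi,n)\in K\times\R^J_{\geq0}$ such that, for each vertex $\chi$ of $\psi$, there is a $j$ with $\chi_j=\chi$ and $n_j=0$. Consider the linear map
\[(\psi,n)\mapsto h=(\psi(\chi_j)+n_j)_{j\in J}\in\R^J/\R.\]
It is surjective on lattices, and its kernel is the cocharacter lattice of $G$. It is a bijection from the support onto $\R^J/\R$, because $\psi$ must be the lower convex hull $\psi_h$ of the points $(\chi_j,h_j)$. The cones of $U$ therefore map bijectively to the cones of a complete fan $\Xi$. Over each affine chart of $Y_\Xi$, the stack $\cm_\Delta$ is the quotient of an affine toric variety by a finite group, with that chart as its coarse space. Hence $\cm_\Delta$ is proper and Deligne--Mumford.

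The fan $\Xi$ refines the secondary fan of the configuration $(\chi_j)$, which is the normal fan of a polytope \cite[Ch.~7]{GKZ}, \cite[Ch.~5]{DRS}. On each secondary cone, $\psi_h$ is linear in $h$. The continuous function $\sum_\ell|\ell(\psi_h)|$ is thus convex on that cone, and its domains of linearity there are the cones of $\Xi$. Adding a large multiple of the support function of the secondary polytope gives a strictly convex function on $\Xi$. So $Y_\Xi$ is projective.

A logarithmic point of $U$ is a pair $(at^\psi,v)$. Using $G(\kappa)$, we can make $a=1$. The remaining scalars act freely on $v$. This gives the description of logarithmic points.

Finally, let $(a,z)$ be coordinates on the dense torus of $Y_{\Sigma'}$, and set
\[\beta(a,z,v)=\sum_{\chi\in A}a_\chi z^\chi v_\chi.\]
This formula is $G$-invariant and $T$-equivariant. On each cone $\rho'$ of $\Sigma'$, some $\chi_0$ minimizes $\psi(\chi)+\<\chi,w\>$ throughout. The ratios $a_\chi z^\chi/a_{\chi_0}z^{\chi_0}$ are regular on the chart of $\rho'$. On the orbit of $\rho'$, the non-zero ratios are indexed by the minimizers at an interior point $(\psi,w)$ of $\rho'$. One of these minimizers is a vertex of $\psi$, so the sum does not vanish. Hence $\beta$ is a morphism. Evaluating it at the distinguished point of $\rho'$ gives $\ini_wR$.
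\end{proof}

\section{Chow Forms of Logarithmic Cycles}

In this section, we extend initial systems from $E$ to a projective compactification. We do this one coordinate at a time.

\subsection{Extension in one direction}
Let $\pi:Q=\P(\O\oplus L)\to Y$ be the projective completion of a $T$-equivariant line bundle $L$ on a $T$-scheme $Y$. Suppose that $\nu\in N$ acts trivially on $Y$, and that $z^\nu$ multiplies $L$ by $z^{-1}$. Let $Q^+$ be the zero section, $Q^-$ the section at infinity, and $Q^\circ$ their complement. Let $q^\pm:Q^\circ\to Q^\pm\subset Q$ be the projections.

For an effective cycle $W$ on $Q^\circ$, we have
\begin{equation}\label{e:basic}
\ini_{\pm\nu}\ol W=\pi^*(\ol W\cdot Q^\pm)+q^\mp_*W.
\end{equation}
Indeed, away from $Q^\mp$ this degeneration is the deformation to the normal cone of the Cartier divisor cut out by $Q^\pm$ \cite[Sec.~5.1]{Fulton}, which gives the first term. The rest of the limit is supported on $Q^\mp$ and is found by applying $\pi_*$.

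An initial system $\Zhat$ on $Q$ is \emph{$\nu$-tight} if, for every $w$ and all sufficiently large $c$, the cycle $\Zhat_{w+c\nu}$ has no component in $Q^+$ and $\Zhat_{w-c\nu}$ has no component in $Q^-$.

\begin{lemma}\label{l:onestep}
Every initial system $Z$ on $Q^\circ$ is the restriction of exactly one $\nu$-tight initial system on $Q$, namely
\begin{equation}\label{e:shoot}
\Zhat_w=\ol{Z_w}+\sum_{c>0}q^+_*Z_{w+c\nu}+\sum_{c<0}q^-_*Z_{w+c\nu}.
\end{equation}
\end{lemma}

\begin{proof}
The sums run over rational $c$ and are finite by Lemma \ref{l:finite}.

We first prove uniqueness. Let $\Zhat$ be a $\nu$-tight extension, and let $B_w$ be the part of $\Zhat_w$ in $Q^+$, regarded as a cycle on $Y$. By (I2) and \eqref{e:basic},
\[B_{w+\epsilon\nu}=B_w,\qquad B_{w-\epsilon\nu}=B_w+\pi_*Z_w.\]
The step function $c\mapsto B_{w+c\nu}$ vanishes for large $c$, so $B_w=\sum_{c>0}\pi_*Z_{w+c\nu}$. The same argument applies to $Q^-$. Thus $\Zhat$ is given by \eqref{e:shoot}.

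We apply this to a single cycle $W$ on $Q^\circ$. The cycles $\ini_u\ol W$ form an initial system by Lemma \ref{l:constant}. For large $c$, we have $\ini_{u\pm c\nu}\ol W=\ini_u\ini_{\pm\nu}\ol W$. Since $\ini_u$ commutes with $\pi^*$, equation \eqref{e:basic} shows that the system is $\nu$-tight. Uniqueness now gives
\begin{equation}\label{e:closure}
\ini_u\ol W=\ol{\ini_uW}+\sum_{c'>0}q^+_*\ini_{u+c'\nu}W+\sum_{c'<0}q^-_*\ini_{u+c'\nu}W,
\end{equation}
and pushing forward to $Y$ gives
\begin{equation}\label{e:push}
\ini_u\pi_*W=\sum_{c'\in\Q}\pi_*\ini_{u+c'\nu}W.
\end{equation}

For existence, define $\Zhat$ by \eqref{e:shoot}. The tightness condition holds because the sums are finite. Refine the subdivision for $Z$ so that its cells project onto the cells of a subdivision of $N_\R/\R\nu$. Lines in direction $\nu$ through two points of one open cell then meet the same open cells in the same order. With Lemma \ref{l:finite}, this proves (I1).

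It remains to check (I2). Fix $w$ and $u$, and for $(c,c')\in\Q^2$ put
\[m(c,c')=\pi_*\ini_{u+c'\nu}Z_{w+c\nu}.\]
By (I2) for $Z$, this equals $\pi_*Z_{w+\epsilon u+(c+\epsilon c')\nu}$ for small $\epsilon$. Consider an open cell that is not parallel to $\nu$. Its preimage under $(\epsilon,b)\mapsto w+\epsilon u+b\nu$ is empty, a point, or the graph of a rational affine function of $\epsilon$ on an interval. So there is a finite set $\Phi\subset\Q^2$ such that, for all small $\epsilon>0$, the line $w+\epsilon u+\R\nu$ meets such cells exactly at $b=c+\epsilon c'$ with $(c,c')\in\Phi$. By Lemma \ref{l:finite}, $m$ vanishes outside $\Phi$. For small $\epsilon$, the part of $\Zhat_{w+\epsilon u}$ in $Q^+$ is therefore
\[\sum_{c'>0}m(0,c')+\sum_{c>0}\sum_{c'\in\Q}m(c,c').\]
By \eqref{e:closure}, the first sum is the part of $\ini_u\ol{Z_w}$ in $Q^+$. By \eqref{e:push}, the second is $\ini_u\sum_{c>0}\pi_*Z_{w+c\nu}$. Their total is the part of $\ini_u\Zhat_w$ in $Q^+$. The parts in $Q^-$ agree in the same way, and the parts meeting $Q^\circ$ agree by (I2) for $Z$.
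\end{proof}

We will need to know that tightness is a closed condition. We isolate boundary components by means of the addition map on Chow varieties, as Katz does in \cite[Sec.~5.3]{Katz}.

\begin{lemma}\label{l:tightclosed}
Suppose that $Y$ is projective. In the $\nu$-fixed locus of a Chow variety of $Q$, the cycles with no component in $Q^+$ form a closed subset. The same holds for $Q^-$.
\end{lemma}

\begin{proof}
The cycles that do have a component in $Q^+$ are the sums of a non-zero effective cycle on $Q^+$ and an effective cycle on $Q$. They form a finite union of images of projective varieties, so our subset is constructible. A $\nu$-invariant subvariety either lies in $Q^+\cup Q^-$ or is the preimage of a subvariety of $Y$. Our subset thus consists of the cycles $\pi^*W+W'$ with $W$ effective on $Y$ and $W'$ effective on $Q^-$. This form is preserved by specialization.
\end{proof}

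\subsection{The Chow form}
Let $P$ be the fiber product over $X$ of the completions $\P(\O\oplus L_i)$. Let $P_i^+$ and $P_i^-$ be the divisors $e_i=0$ and $e_i=\infty$, and let $\nu_1,\dots,\nu_r$ be the standard basis of $N$. An initial system on $P$ is \emph{tight} if it is $\nu_i$-tight with respect to $P_i^\pm$ for every $i$. For $\alpha\in\{-,0,+\}^r$, let $q^\alpha:E\to P$ replace $e_i$ by $\infty$, $e_i$ or $0$ according as $\alpha_i$ is $-$, $0$ or $+$.

\begin{proposition}\label{p:extend}
Every initial system $Z$ on $E$ is the restriction of exactly one tight initial system on $P$, namely
\begin{equation}\label{e:orthant}
\Zhat_w=\sum_{w'\in N_\Q}q^{\sgn(w'-w)}_*Z_{w'}.
\end{equation}
\end{proposition}

\begin{proof}
Let $P^{(j)}\subset P$ be the open set where $e_i\neq0,\infty$ for all $i>j$. Then $P^{(0)}=E$, $P^{(r)}=P$, and Lemma \ref{l:onestep} applies to $Q=P^{(j)}$, $Q^\circ=P^{(j-1)}$ and $\nu=\nu_j$. The restriction of a tight system to $P^{(j)}$ is $\nu_j$-tight, so uniqueness follows by induction.

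Applying Lemma \ref{l:onestep} $r$ times produces an initial system given by \eqref{e:orthant}. We must show that it is tight. The components of $\Zhat_{w+c\nu_i}$ in $P_i^+$ come from terms $q^\alpha_*Z_{w'}$ with $\alpha_i=+$. For such a term, $w'$ lies in $w+\sum_{\alpha_j\neq0}\Q\nu_j$, a set that does not depend on $c$. By Lemma \ref{l:finite}, only finitely many $w'$ in this set have $q^\alpha_*Z_{w'}\neq0$. For large $c$, none of them satisfies $w'_i>w_i+c$. The argument for $P_i^-$ is the same.
\end{proof}

Fix $m$ such that $\O(\sum P_i^-)\otimes H^m$ is very ample on $P$, and use this line bundle to embed $P$ equivariantly in projective space. Let $V$ be a representation of $T$, enlarged as in section 4, with
\[\Chow_{d,m^d\delta}(P)\subset\P(V).\]

\begin{corollary}\label{c:chowform}
Logarithmic $d$-cycles of degree $\delta$ correspond bijectively to logarithmic vectors $R$ in $V$ such that
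\begin{enumerate}
\item for every $w$, the point $\ini_wR$ is the Chow form of a cycle on $P$ whose restriction to $E$ is supported in $E_w$;
\item these cycles form a tight system.
\end{enumerate}
The logarithmic cycle is obtained from $R$ by restricting these cycles to $E$.
\end{corollary}

\begin{proof}
By Propositions \ref{p:glue} and \ref{p:extend}, it suffices to show that if $Z$ is a logarithmic cycle of degree $\delta$, then every $\Zhat_w$ has degree $m^d\delta$. Limits in $P$ preserve degree, so by (I1) and (I2) we may take $w=0$. Let $s=(s_1,\dots,s_r):X\to P$. On $E_{w'}$, the map $q^{\sgn w'}$ equals $s\circ\pr$. Hence $\Zhat_0=s_*\sum_{w'}\pr_*Z_{w'}$. The image of $s$ misses each $P_i^-$, so the polarization of $P$ pulls back to $H^m$.
\end{proof}

We call $R$ the \emph{Chow form} of the logarithmic cycle.

\section{Construction of the Logarithmic Chow Variety}

In this section, we impose the conditions of Corollary \ref{c:chowform} on the stacks $\cm_\Delta$. There are finitely many polytopes $\Delta$ to consider, because they all lie in the convex hull of the weights of $V$.

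\begin{lemma}\label{l:cutout}
There is a reduced closed substack $\cc_\Delta\subset\cm_\Delta$ whose logarithmic points are the logarithmic vectors with polytope $\Delta$ that satisfy the two conditions of Corollary \ref{c:chowform}.
\end{lemma}

\begin{proof}
The fan $\Sigma'$ refines the hyperplanes $w_i=0$, so there is an equivariant morphism $\zeta:\cm'_\Delta\to(\P^1)^r$. It sends $y(R,w)$ to $\lim z^w$, and the fiber of $\tau$ over this point is $E_w$. The union of $(P\setminus E)\times\cm'_\Delta$ with the locus $\tau=\zeta$ in $E\times\cm'_\Delta$ is closed in $P\times\cm'_\Delta$. Let $F$ be the set of $y$ such that $\beta(y)$ lies in $\Chow_{d,m^d\delta}(P)$ and has support in the fiber of this union. It is $T$-stable, and it is closed by Lemma \ref{l:closed}. Lemma \ref{l:spread} applied to $F$ shows that condition (1) defines a closed substack.

The ray through $(0,\pm\nu_i)$ is a cone of $\Sigma'$. Let $\cm_i^\pm\subset\cm'_\Delta$ be the corresponding divisor. It is associated to the quotient of the star of that ray, a fan in $N_\Sigma\times N/\Z\nu_i$ that is again equidimensional over $\Sigma$. Its distinguished points over $R$ are the points $y(R,w\pm c\nu_i)$ for $w\in N_\Q$ and $c$ large. The subgroup $\nu_i$ fixes $\cm_i^\pm$ pointwise, so $\beta$ maps $\cm_i^\pm$ into the $\nu_i$-fixed locus. By Lemma \ref{l:tightclosed}, the set of $y\in\cm_i^\pm\cap F$ for which $\beta(y)$ has no component in $P_i^\pm$ is closed. Applying Lemma \ref{l:spread} to these $2r$ sets imposes condition (2).
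\end{proof}

We can now prove Theorem \ref{t:main}.

\begin{proof}
Define
\[\Chow^{\log}_{d,\delta}(X,D)=\coprod_\Delta\cc_\Delta.\]
It is proper with projective coarse space by Proposition \ref{p:stack}. Each piece is charted, and we may regard the finitely many fans as subfans of their product.

Let $\cc'_\Delta$ be the part of $\cm'_\Delta$ lying over $\cc_\Delta\times\A^r$. It is the modification associated to a subdivision of $\Sigma\times\R^r_{\geq0}$. On the reduction of $\cc'_\Delta$, the morphism $\beta$ factors through $\Chow_{d,m^d\delta}(P)$. Pull back the universal cycle and restrict it to $E\times\cc'_\Delta$. The result is $T$-invariant and is supported on the closed substack $E\times_{\A^r}\cc'_\Delta$, so it is a family $\cz$ of logarithmic cycles. Its value at $R$ consists of the restrictions to $E$ of the cycles with Chow forms $\ini_wR$. The theorem follows from Corollary \ref{c:chowform}.
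\end{proof}

The logarithmic structure of $\cc_\Delta$ is trivial exactly where $\psi$ is constant, and there $Z_w=\ini_wZ_0$. Conversely, let $W$ be an effective cycle on $E_0=X\setminus D$. The system $(\ini_w\ol W)$ on $P$ is tight by the proof of Lemma \ref{l:onestep}, and its logarithmic vector is the usual Chow form of $\ol W$ with $\psi=0$. The points with trivial logarithmic structure are therefore the effective cycles on $X\setminus D$. For $D=0$, we recover the classical Chow variety.

A cycle $W$ on $X\setminus D$ over a field of Puiseux series also gives a logarithmic cycle, formed by the specializations of the translates $t^w\cdot W$. Not all logarithmic cycles arise in this way. In Serre's example \cite[VI.3.2]{Hartshorne}, $X$ is a complex ruled surface, $D$ is a section with trivial normal bundle, and $X\setminus D$ contains no complete curve. Here $E_w=D\times\Gm$ for $w>0$. Setting $Z_1=D\times\{1\}$ and $Z_w=0$ for $w\neq1$ defines a logarithmic $1$-cycle. The closure of any curve over the Puiseux series meets $D$, so the system of such a curve is non-zero for arbitrarily large $w$ and cannot equal $Z$.

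\section{The Universal Property}

In this section, we prove Theorem \ref{t:universal} by constructing the graph of the classifying morphism. Let $Z$ be a family over $S\to\ca_\Sigma$.

Only finitely many degrees occur among the values $Z_\xi$. Indeed, the number of vertices that contribute to the degree is bounded by the number of cones in the subdivision defining $S'$. The closures in $P$ of the fibers $Z_y$ have bounded degree, by generic flatness and Noetherian induction on $S'$. Let $\cc$ be the union of the stacks $\Chow^{\log}_{d,\delta}(X,D)$ for the degrees that occur, and let $\Sigma_\cc$ be its fan, with lattice $N_\cc$.

\begin{lemma}\label{l:graph}
There is a subdivision $\Theta$ of $\Sigma\times\Sigma_\cc$ and a closed substack $I$ of the associated modification of $S\times\cc$ whose logarithmic points are the pairs $(\xi,\eta)$ with $Z_\xi=\cz_\eta$. The morphism $I\to S$ is proper and is an equivalence on logarithmic points.
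\end{lemma}

\begin{proof}
Pull both families back to a common subdivision $\Theta'$ of $\Sigma\times\Sigma_\cc\times\R^r_{\geq0}$. After subdividing, we may assume that $\Theta'$ is equidimensional over a subdivision $\Theta$ of $\Sigma\times\Sigma_\cc$. The locus where the two relative cycles agree is $T$-stable, and it is closed by Lemma \ref{l:closed}. Lemma \ref{l:spread} produces $I$. The last assertion follows from Theorem \ref{t:main}.
\end{proof}

\begin{lemma}\label{l:homeo}
There are alterations $S_1\to S$ and $I_1\to I$ such that $I\to S$ lifts to a morphism $I_1\to S_1$ that is strict, representable, finite and bijective on geometric points.
\end{lemma}

\begin{proof}
Choose a subdivision $\Sigma_1$ of $\Sigma$ over which the pullback $\Theta_1$ of $\Theta$ is equidimensional. A cone of $\Theta_1$ that maps injectively is the graph of a rational linear map on a cone of $\Sigma_1$. Choose $n$ that clears the denominators of all these maps. Give $\Sigma_1$ the lattice $nN_\Sigma$ and $\Theta_1$ the lattice $nN_\Sigma\times N_\cc$. Then each cone of $\Theta_1$ that maps injectively is isomorphic, with its lattice, to its image. Let $S_1$ and $I_1$ be the resulting alterations. The morphism $I_1\to S_1$ is proper and is an equivalence on logarithmic points.

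Let $p$ be a geometric point of $I_1$, and let $\theta$ be its cone. Suppose that $\theta$ does not map injectively. Then its interior contains distinct rational points $x,x'$ with the same image. Fix an isomorphism in $\ca_{\Theta_1}$ between the image of $p$ and the distinguished point of $\theta$. With this isomorphism, $x$ and $x'$ define non-isomorphic logarithmic points of $I_1$ whose images in $S_1$ are isomorphic. This is a contradiction, so $I_1\to S_1$ is strict.

Lifting a logarithmic point along a strict morphism is the same as lifting its underlying point. Each geometric fiber of $I_1\to S_1$ therefore has a single point, and that point has no automorphisms. Hence the morphism is representable and bijective on geometric points. Being proper, it is finite.
\end{proof}

Theorem \ref{t:universal} follows from these two lemmas.

\begin{proof}
In characteristic zero, a finite morphism that is bijective on geometric points induces isomorphisms on residue fields. So $S_1^{\sn}\to S_1$ has a unique lift to $I_1$ \cite[I.7.2]{Kollar}. The lift is logarithmic because $I_1\to S_1$ is strict. Let $g$ be its composition with $I_1\to\cc$. By Lemma \ref{l:graph}, $Z_\xi=\cz_{g(\xi)}$ for all $\xi$.

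Let $g'$ be another morphism with this property. By Theorem \ref{t:main}, $g$ and $g'$ agree on logarithmic points, so they induce the same maps of cones. It follows that the morphism $S_1^{\sn}\to S\times\cc$ given by $g'$ lifts to the alteration defined by $\Theta_1$. The lift sends every point into $I_1$, and it factors through $I_1$ because $S_1^{\sn}$ is reduced. It is then the unique lift found above, so $g'\cong g$. An automorphism of $g$ is trivial at every logarithmic point. Since $\cc$ has unramified diagonal, the automorphism is trivial.
\end{proof}

\section{Cycle Maps}

In this section, we prove Theorem \ref{t:cyclemaps}. Sheaves give relative cycles directly. For maps, we first flatten the source over an expansion by the toroidal method of \cite{AK}.

Let $Y\to S$ and $Y\to X$ be as in part (2) of the theorem. Give $Y_E=Y\times_XE$ the logarithmic structure pulled back from $Y$. The morphism $\tau$ is strict for the logarithmic structure on $E$ pulled back from $X$, so we have a $T$-equivariant logarithmic morphism $Y_E\to S\times\A^r$.

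\begin{lemma}\label{l:flatten}
There is a subdivision of $\Sigma\times\R^r_{\geq0}$ for which the fine saturated base change $Y'\to S'$ of $Y_E\to S\times\A^r$ is flat of relative dimension $d$.
\end{lemma}

\begin{proof}
Locally $Y_E=Y\times T$. By equivariance, the forms $d\log\tau_i$ restrict to a basis of the invariant forms on $T$. They are therefore part of a local basis of the logarithmic differentials of $Y_E$ over $S$. By \cite[Prop 3.12]{Kato}, the morphism $Y_E\to S\times\A^r$ is logarithmically smooth of relative dimension $d$. By Kato's structure theorem \cite[Thm 3.5]{Kato}, it is \'etale locally a base change of a dominant toric morphism of relative dimension $d$ whose target is an affine chart of $Y_\Sigma\times\A^r$. Finitely many of these local models suffice.

Choose a nonsingular subdivision of $\Sigma\times\R^r_{\geq0}$ over which all the corresponding maps of fans become equidimensional. The local models of $Y'\to S'$ are then equidimensional morphisms from toric varieties to smooth varieties. Toric varieties are Cohen--Macaulay, so these morphisms are flat.
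\end{proof}

We finish with the proof of Theorem \ref{t:cyclemaps}.

\begin{proof}
In case (1), the pullback of the sheaf to $E\times_{\A^r}S'$ is $T$-equivariant and flat over $S'$. Its $d$-dimensional cycle is a $T$-invariant effective relative cycle.

In case (2), take $S'$ as in Lemma \ref{l:flatten}. The morphisms $Y'\to Y_E\to E\times S$ are proper, and $E\times_{\A^r}S'$ is separated over $E\times S$. Hence the equivariant morphism $Y'\to E\times_{\A^r}S'$ is proper. The pushforward of the fundamental cycle of $Y'$ over $S'$ is the required family.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).

\bibitem{AW} D.~Abramovich and J.~Wise, \emph{Birational invariance in logarithmic Gromov--Witten theory}, Compos. Math. \textbf{154} (2018).

\bibitem{AM} K.~Ascher and S.~Molcho, \emph{Logarithmic stable toric varieties and their moduli}, arXiv:1412.3766.

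\bibitem{DRS} J.~De Loera, J.~Rambau and F.~Santos, \emph{Triangulations}, Springer, 2010.

\bibitem{DFS} A.~Dickenstein, E.~M.~Feichtner and B.~Sturmfels, \emph{Tropical discriminants}, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem{Fink} A.~Fink, \emph{Tropical cycles and Chow polytopes}, Beitr. Algebra Geom. \textbf{54} (2013).

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GKZ} I.~Gelfand, M.~Kapranov and A.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem{GS} M.~Gross and B.~Siebert, \emph{Logarithmic Gromov--Witten invariants}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem{Hartshorne} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

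\bibitem{KSZ} M.~Kapranov, B.~Sturmfels and A.~Zelevinsky, \emph{Quotients of toric varieties}, Math. Ann. \textbf{290} (1991).

\bibitem{Kato} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Katz} E.~Katz, \emph{Tropical realization spaces for polyhedral complexes}, arXiv preprint, 2010.

\bibitem{KHPT} P.~Kennedy-Hunt, \emph{Logarithmic Pandharipande--Thomas spaces and the secondary polytope}, arXiv:2112.00809.

\bibitem{KHQuot} P.~Kennedy-Hunt, \emph{The logarithmic Quot space: foundations and tropicalisation}, arXiv:2308.14470.

\bibitem{KHR} P.~Kennedy-Hunt and D.~Ranganathan, \emph{Logarithmic Quot spaces, boundedness, and $K$-tropicalizations}, arXiv:2508.08175.

\bibitem{Kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{LW} J.~Li and B.~Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. \textbf{23} (2015).

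\bibitem{MRDT} D.~Maulik and D.~Ranganathan, \emph{Logarithmic Donaldson--Thomas theory}, arXiv:2006.06603.

\bibitem{MRcurves} D.~Maulik and D.~Ranganathan, \emph{Logarithmic enumerative geometry for curves and sheaves}, arXiv:2311.14150.

\bibitem{MRtoric} D.~Maulik and D.~Ranganathan, \emph{The GW/PT conjectures for toric pairs}, arXiv:2603.07772.

\bibitem{Okounkov} A.~Okounkov, \emph{Takagi lectures on Donaldson--Thomas theory}, arXiv:1802.00779.

\bibitem{OlssonLog} M.~Olsson, \emph{Logarithmic geometry and algebraic stacks}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003).

\bibitem{OlssonAV} M.~Olsson, \emph{Compactifying moduli spaces for abelian varieties}, Lecture Notes in Math. 1958, Springer, 2008.

\bibitem{SV} A.~Suslin and V.~Voevodsky, \emph{Relative cycles and Chow sheaves}, in Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143, Princeton Univ. Press, 2000.

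\end{thebibliography}

\end{document}
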